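\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\FL}{\mathrm{F}L}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Reweighted Relators and the Density Threshold for Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random group at density $d$ is given by $n$ generators and $(2n-1)^{d\ell}$ random relators of length $\ell$. \.Zuk's spectral criterion yields Kazhdan's property (T) for $d>\frac13$, while Ashcroft showed that property (T) fails for $d<\frac14$. We give a spectral criterion for \emph{weighted} relators that reaches the lower bound. In Gromov's model, where $\ell\to\infty$ through arbitrary integers, we prove that for $d>\frac14$ a random group has property (T), and has a fixed point in every isometric action on $L^p$ for $2\leq p\leq c\ell/\log\ell$. For fixed even $\ell$ and $n\to\infty$, we prove property (T) for $d>\frac14+\frac1{2\ell}$. In particular, the threshold in the square model is exactly $\frac38$. The last result uses weights in the spirit of Golowich's reweighting of high-dimensional expanders: we move all of the weight onto a rare class of overlapping relators, which the uniform weights hide.
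\end{abstract}

\section{Introduction}
A finitely generated group has Kazhdan's property (T) if each of its isometric actions on a Hilbert space has a fixed point. Such groups are a classical source of expander graphs. They are also closely tied to high-dimensional expanders, because \.Zuk's criterion~\cite{Zuk03} derives property (T) from spectral expansion of the links of a 2-dimensional complex. A well-known application of this criterion is that groups with sufficiently many random relators have property (T).

In this paper we ask how many random relators are needed. We determine the critical density in Gromov's model and in the square model, and we improve the known bounds for almost every fixed relator length.

\subsection{Property (T) in random groups}
Fix $n\geq2$ and $\ell\geq3$, and put $q=2n-1$. Let $\Gamma(n,\ell,M)$ be the group with $n$ generators and $M$ relators, chosen independently and uniformly among the cyclically reduced words of length $\ell$. The \textbf{density} is $d$ when $M=\lfloor q^{d\ell}\rfloor$. Two limits are commonly studied.
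\begin{enumerate}
\item In \textbf{Gromov's model}~\cite{Gro93}, $n$ is fixed and $\ell\to\infty$.
\item In the \textbf{$\ell$-gonal model}, $\ell$ is fixed and $n\to\infty$. The case $\ell=4$ is the \textbf{square model}.
\end{enumerate}
The phrase ``with high probability'' refers to the relevant limit. For $d>\frac12$ the group has at most two elements with high probability, so the interesting range is $d<\frac12$.

Locating the critical density for property (T) is a long-standing problem (see Ollivier's survey~\cite{Oll05}). In Gromov's model, property (T) holds for $d>\frac13$. This is due to \.Zuk~\cite{Zuk03} and Kotowski and Kotowski~\cite{KK13} when $3\mid\ell$, and to Ashcroft~\cite{Ash21} in general. Oppenheim~\cite{Opp21} obtained fixed points on $L^p$ spaces for $d>\frac13$. In the other direction, property (T) fails for $d<\frac15$ by Ollivier and Wise~\cite{OW11}, for $d<\frac5{24}$ by Mackay and Przytycki~\cite{MP15}, and for $d<\frac14$ by Ashcroft~\cite{Ash22}.

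In the $\ell$-gonal model, property (T) holds for $d>\lceil\ell/3\rceil/\ell$ (see~\cite{Ash21,Mon22}). Odrzyg\'o\'zd\'z~\cite{Odr19} showed that $\frac13$ is the threshold for $\ell=6$, and that property (T) fails in the square model for $d<\frac38$. For $\ell=4$ the bound $\lceil\ell/3\rceil/\ell$ equals $\frac12$. To our knowledge, property (T) was therefore not known at any nontrivial density of the square model.

\subsection{Contributions}
We show that in Gromov's model, $O(\ell^3q^{\ell/4})$ relators suffice for property (T), for all large $\ell$. At each density $d>\frac14$ we also obtain fixed points on $L^p$ for $p$ up to order $\ell/\log\ell$. In the $\ell$-gonal model we improve on $\lceil\ell/3\rceil/\ell$ for every $\ell\notin\{3,5,6,9\}$, and for $\ell=4$ our bound matches the $\frac38$ of Odrzyg\'o\'zd\'z.

We recall a 2026 announcement by Oppenheim of property (T) in Gromov's model for $d>\frac14$ when $4\mid\ell$. We have not been able to verify this recollection, and we claim no priority for that case. Our results go beyond such a statement in three ways: they hold for all lengths, they apply to $L^p$ spaces, and they cover the $\ell$-gonal model.

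Our reweighting for the square model is in the spirit of Golowich's improvement~\cite{Gol21} of the complexes of Liu, Mohanty, and Yang~\cite{LMY20}. There the faces fall into types arranged along a path, and uniform weights make the types at the ends of the path too rare to matter. Golowich keeps the product structure, weights each type by roughly the inverse of its frequency, and then needs to compute only local spectra. Here we keep the group and treat the weights of the relators as free parameters. We examine one local graph for each position along a relator, rather than a single link. For Gromov's model, uniform weights then suffice. For the square model, the decisive relators are the rare ones that overlap another relator, and we reach the sharp density by weighting these by the inverse of their probability of appearing.

Other ingredients also have precedents. Following a harmonic map along random words goes back to Gromov~\cite{Gro03} and Silberman~\cite{Sil03}; see also~\cite{IKN12}. The $p$-energy was used to find fixed points on $L^p$ by Bourdon~\cite{Bou12}, and then for random groups in~\cite{DM19,dLdlS21}. Overlapping cells are the obstacle that the wall constructions of~\cite{MP15,Odr19} have to work around.

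Section~\ref{sec:prelim} collects definitions and standard tools. Section~\ref{sec:construct} states the main results, defines the weights, and shows that their local graphs expand. Section~\ref{sec:local} derives fixed points from this local expansion. Section~\ref{sec:conc} discusses what remains open.

\section{Background and preliminaries}
\label{sec:prelim}
Let $S$ consist of the $n$ generators and their inverses, so $|S|=q+1\leq\frac43q$. Let $W_t$ be the set of reduced words of length $t$, so $|W_t|=(q+1)q^{t-1}$, and let $C_\ell\subset W_\ell$ be the set of cyclically reduced words. We use the same symbol for a word and for the group element that it represents.

\begin{definition}
A group has \textbf{property $\FL^p$} if each of its actions by affine isometries on a real $L^p$ space has a fixed point.
\end{definition}
For countable groups, $\FL^2$ is equivalent to property (T) by the Delorme--Guichardet theorem~\cite[Section 2.12]{BHV08}. Property $\FL^p$ passes to quotients, so adding relators preserves it.

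For $2\leq p<\infty$ and $y\in L^p$, let $J(y)=|y|^{p-2}y\in L^{p'}$, where $\frac1p+\frac1{p'}=1$. This is the unique functional with $\ip{J(y)}{y}=\|y\|^p$ and $\|J(y)\|=\|y\|^{p-1}$. By uniqueness, $\ip{J(Ay)}{Az}=\ip{J(y)}{z}$ for every surjective linear isometry $A$. The derivative of $\|\cdot\|^p$ at $y$ is $pJ(y)$.

We measure the expansion of a weighted bipartite graph with the following norm.
\begin{definition}
Let $U,V$ be finite sets with their uniform probability measures, and let $\theta\in\mathbb R^{U\times V}$. Then $\|\theta\|_{(p)}$ is the norm of the operator $L^p(V)\to L^p(U)$ that maps $\phi$ to $u\mapsto|U|\sum_v\theta(u,v)\phi(v)$.
\end{definition}
Thus $\|\theta\|_{(2)}$ is $\sqrt{|U||V|}$ times the spectral norm of $\theta$, and $\|\theta\|_{(\infty)}=|U|\max_u\sum_v|\theta(u,v)|$. By Fubini's theorem the operator has the same norm on $L^p$-valued functions. Hence for $\psi:U\to L^{p'}$ and $\phi:V\to L^p$,
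\begin{equation}
\label{eq:mixing}
\Big|\sum_{u,v}\theta(u,v)\ip{\psi(u)}{\phi(v)}\Big|\leq\|\theta\|_{(p)}\big(\E_u\|\psi(u)\|^{p'}\big)^{1/p'}\big(\E_v\|\phi(v)\|^p\big)^{1/p}.
\end{equation}
The Riesz--Thorin theorem gives $\|\theta\|_{(p)}\leq\|\theta\|_{(2)}^{2/p}\|\theta\|_{(\infty)}^{1-2/p}$ for $p\geq2$. Finally, if $|\theta|\leq\tau\rho$ entrywise for a probability measure $\rho$ with uniform marginals, then $\|\theta\|_{(2)}\leq\tau$ by Cauchy--Schwarz.

We also use two standard results.

\begin{theorem}[Matrix Bernstein inequality, {\cite[Theorem 1.6]{Tro12}}]
\label{thm:bernstein}
Let $X_1,\dots,X_k$ be independent random $N_1\times N_2$ matrices with $\E X_i=0$ and $\|X_i\|\leq R$. Suppose that $\|\sum_i\E X_iX_i^*\|$ and $\|\sum_i\E X_i^*X_i\|$ are at most $\sigma^2$. Then for $\tau\geq0$,
$$\Pr\Big[\Big\|\sum_iX_i\Big\|\geq\tau\Big]\leq(N_1+N_2)\exp\Big(-\frac{\tau^2/2}{\sigma^2+R\tau/3}\Big).$$
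\end{theorem}

\begin{theorem}[Ekeland's principle, \cite{Eke74}]
\label{thm:ekeland}
Let $F\geq0$ be a continuous function on a Banach space, and let $\epsilon>0$. Then there is a point $x$ such that $F(y)\geq F(x)-\epsilon\|y-x\|$ for all $y$.
\end{theorem}

\section{Construction}
\label{sec:construct}
Let $\Gamma$ be a quotient of the free group on our $n$ generators. The definitions below attach weights to the relators of $\Gamma$, and attach a bipartite graph to each position along a relator.

\begin{definition}
A \textbf{weighting} of $\Gamma$ is a finite nonnegative measure $\nu$ on $C_\ell$, supported on words that are trivial in $\Gamma$. It is \textbf{symmetric} if it is invariant under the $2\ell$ maps of $C_\ell$ generated by cyclic rotation and inversion. The average of the $2\ell$ images of $\nu$ is a symmetric weighting, denoted $\nu^\sym$.
\end{definition}

\begin{definition}
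For $2\leq t\leq\ell$, the \textbf{window graph} of $\nu$ is the matrix
$$\nu_t(u,v)=\nu\{r:r\text{ begins with }uv\},\qquad u\in W_{\lfloor t/2\rfloor},\ v\in W_{\lceil t/2\rceil}.$$
Let $\rho_t(u,v)$ equal $1/|W_t|$ if $uv$ is reduced and $0$ otherwise. The weighting $\nu$ is \textbf{$(L,\lambda,p)$-balanced} if the following hold:
\begin{enumerate}
\item $\nu\{r:r\text{ begins with }s\}\geq(1-\lambda)/|S|$ for every $s\in S$.
\item $\|\nu_t-\rho_t\|_{(p)}\leq\lambda$ for every $2\leq t\leq L$.
\end{enumerate}
\end{definition}
Both conditions are preserved by averaging weightings. For a symmetric weighting, $\nu_2$ is essentially the link that appears in \.Zuk's criterion. The graph $\nu_t$ has only about $q^{t/2}$ vertices, so it can expand even when few words of length $t$ occur in relators.

\subsection{Main results}
The following two theorems are proved in Section~\ref{sec:local}.

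\begin{theorem}
\label{thm:gromov}
Fix $n\geq2$ and let $\ell\to\infty$.
\begin{enumerate}
\item There is $C=C(n)$ such that if $M\geq C\ell^3q^{\ell/4}$, then $\Gamma(n,\ell,M)$ has property (T) with high probability.
\item For each $d>\frac14$ there is $c=c(n,d)>0$ such that, with high probability, the random group at density $d$ has property $\FL^p$ for all $2\leq p\leq c\ell/\log\ell$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{thm:gonal}
Fix $\ell\geq3$ and let $n\to\infty$. The random group at density $d$ has property (T) with high probability provided that
$$d>\frac{\ell+2}{4\ell}\quad\text{for even }\ell,\qquad\qquad d>\frac{\lfloor\ell/4\rfloor+1}{\ell}\quad\text{for odd }\ell.$$
\end{theorem}
Together with~\cite{Ash22} and~\cite{Odr19}, these theorems show that the critical density is $\frac14$ in Gromov's model and $\frac38$ in the square model.

\subsection{Expansion of the window graphs}
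This section shows that a random weighting is balanced if it has the correct mean and no large atoms. We first compare cyclically reduced words with reduced words. For $w\in W_t$, let $P(w)$ be the probability that a uniform element of $C_\ell$ begins with $w$.

\begin{lemma}
\label{lem:prefix}
If $1\leq t\leq\ell-1$ and $w\in W_t$, then $\big|\,|W_t|P(w)-1\big|\leq5q^{t-\ell}$.
\end{lemma}
\begin{proof}
Let $B\in\{0,1\}^{S\times S}$ have $B(s,s')=1$ exactly when $s'\neq s^{-1}$. This symmetric matrix has eigenvalue $q$ on the constants and norm $1$ on their orthogonal complement. Every entry of $B^j$ is therefore within $1$ of $q^j/|S|$.

The number of elements of $C_\ell$ that begin with $w$ is $B^{\ell-t+1}(w_t,w_1)$. It is within a factor $1\pm\epsilon$ of a number independent of $w$, where $\epsilon=\frac43q^{t-\ell}\leq\frac49$. Hence $\big|\,|W_t|P(w)-1\big|\leq2\epsilon/(1-\epsilon)\leq5q^{t-\ell}$.
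\end{proof}

Call a random measure \textbf{$\omega$-spread} if it is a sum of finitely many independent random point masses, each with weight in $[0,\omega]$. The image of an $\omega$-spread measure under a fixed map is again $\omega$-spread.

\begin{lemma}
\label{lem:sample}
Let $|U|,|V|\leq N$ and $0<\tau\leq1$. Let $\mu$ be an $\omega$-spread measure on $U\times V$ such that $\E\mu$ has row sums at most $2/|U|$ and column sums at most $2/|V|$. Then with probability at least $1-6N\exp(-\tau^2/(6\omega N))$, we have $\|\mu-\E\mu\|_{(2)}\leq\tau$, and all row and column sums of $\mu$ are within $\tau/|U|$ and $\tau/|V|$, respectively, of their means.
\end{lemma}
\begin{proof}
Write $\mu=\sum_i\mu_i$ as a sum of independent point masses, and put $X_i=\sqrt{|U||V|}\,(\mu_i-\E\mu_i)$. Then $\|X_i\|\leq2\omega N$. The matrix $\mu_i\mu_i^*$ is diagonal, and its diagonal is at most $\omega$ times the vector of row sums of $\mu_i$. Therefore
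$$\sum_i\E X_iX_i^*\preceq|U||V|\sum_i\E\mu_i\mu_i^*\preceq2\omega N\cdot I,$$
and the same bound holds for $\sum_i\E X_i^*X_i$. By Theorem~\ref{thm:bernstein}, the norm bound fails with probability at most $2N\exp(-\tau^2/(6\omega N))$.

The same values of $R$ and $\sigma^2$ are valid for the scalar given by $|U|$ times a row sum, or by $|V|$ times a column sum. Each of these at most $2N$ scalars thus deviates by $\tau$ with probability at most $2\exp(-\tau^2/(6\omega N))$.
\end{proof}

\begin{proposition}
\label{prop:balanced}
Let $2\leq L\leq\ell-1$, let $N=|W_{\lceil L/2\rceil}|$, and let $5q^{L-\ell}\leq\tau\leq\frac12$. Let $\nu$ be an $\omega$-spread measure whose mean is the uniform probability measure on $C_\ell$. Then with probability at least
$$1-12\ell^2N\exp\Big(-\frac{\tau^2}{6\omega N}\Big),$$
the measure $\nu^\sym$ is $(L,3(2\tau)^{2/p},p)$-balanced for all $2\leq p<\infty$.
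\end{proposition}
\begin{proof}
Let $\nu'$ be one of the $2\ell$ images of $\nu$, and let $2\leq t\leq L$. The mean of $\nu'$ is also uniform, so Lemma~\ref{lem:prefix} gives $|\E\nu'_t-\rho_t|\leq\tau\rho_t$ entrywise. Since $\rho_t$ has uniform marginals, Lemma~\ref{lem:sample} applies to $\nu'_t$. We take a union bound over $\nu'$ and $t$.

On the resulting event, $\|\nu'_t-\rho_t\|_{(2)}\leq2\tau$, and the row sums of $\nu'_t$ are within a factor $1\pm2\tau$ of uniform. The latter gives $\|\nu'_t-\rho_t\|_{(\infty)}\leq3$, so interpolation gives $\|\nu'_t-\rho_t\|_{(p)}\leq3(2\tau)^{2/p}$. The row sums for $t=2$ give the condition on first letters. Averaging over $\nu'$ completes the proof.
\end{proof}

\subsection{Weights of overlapping relators}
\label{sec:overlap}
We will see that property (T) follows from balance up to $L=\lfloor\ell/2\rfloor+1$. Suppose now that $\ell=4a$ is fixed. The last window then has odd length $2a+1$, and its graph has about $q^{a+1}$ vertices on one side. With far fewer than $q^{a+1}$ relators, most of these vertices are isolated. We replace this window by pairs of relators that overlap.

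\begin{definition}
\label{def:pair}
Let $\ell=4a$. A \textbf{pair weighting} of $\Gamma$ is a finite nonnegative measure $\kappa$ on pairs $(r,r')$ of words in $C_\ell$ that are trivial in $\Gamma$ and agree in their first $a+1$ letters. Let $\kappa^1,\kappa^2$ be its marginals. Let $\bar\kappa$ be its image on $W_a\times W_a$ under the map that records letters $a+2,\dots,2a+1$ of each word. We call $\kappa$ \textbf{$\lambda$-balanced} if the following hold:
\begin{enumerate}
\item The weighting $\frac12(\kappa^1+\kappa^2)^\sym$ is $(2a,\lambda,2)$-balanced.
\item All row and column sums of $\bar\kappa$ are at least $(1-\lambda)/|W_a|$, and $\|\bar\kappa-\upsilon\|_{(2)}\leq\lambda$, where $\upsilon$ is the uniform probability measure on $W_a\times W_a$.
\end{enumerate}
\end{definition}

\begin{proposition}
\label{prop:pairs}
Fix $\ell=4a$, $d>(a+\frac12)/\ell$, and $0<\lambda<1$, and let $n\to\infty$. With high probability, the random group at density $d$ has a $\lambda$-balanced pair weighting.
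\end{proposition}
\begin{proof}
View the relators as the first $M$ terms of an infinite sequence of independent uniform words in $C_\ell$. Let $K_1,K_2$ be independent Poisson variables of mean $M/4$. Let $R_1$ consist of the first $K_1$ words of the sequence and $R_2$ of the next $K_2$. With high probability $K_1+K_2\leq M$, in which case all of these words are relators.

Call $w\in W_{a+1}$ \emph{shared} if both $R_1$ and $R_2$ contain a word that begins with $w$, and in that case let $r_w$ and $r'_w$ be the first such words. By Poisson splitting, these data are independent for different $w$. The word $w$ is shared with probability
$$\alpha_w=\big(1-e^{-MP(w)/4}\big)^2.$$
Given that $w$ is shared, $r_w$ and $r'_w$ are independent and uniform among the elements of $C_\ell$ that begin with $w$. Define
\begin{equation}
\label{eq:weights}
\kappa=\sum_{w\text{ shared}}\frac{P(w)}{\alpha_w}\,\delta_{(r_w,r'_w)}.
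\end{equation}
The factor $1/\alpha_w$ cancels the probability of being shared, so $\E\kappa^1$ and $\E\kappa^2$ are exactly uniform on $C_\ell$.

We have $1-e^{-y}\geq\frac12\min\{y,1\}$ for $y\geq0$, and $P(w)=\Theta(q^{-a-1})$ by Lemma~\ref{lem:prefix}. Hence $\kappa$ is $\omega$-spread with $\omega=O(q^{a+1}/M^2+q^{-a-1})$. For $N=|W_a|$ this gives
\begin{equation}
\label{eq:omega}
\omega N=O\big(q^{2a+1-2d\ell}+q^{-1}\big)=q^{-\Omega(1)}.
\end{equation}
Apply Proposition~\ref{prop:balanced} to $\kappa^1$ and to $\kappa^2$, with $L=2a$, $p=2$, and $\tau=\lambda/6$. By~(\ref{eq:omega}), the first condition of Definition~\ref{def:pair} holds with high probability.

For the second condition, note that
$$\E\bar\kappa(v,v')=\sum_w\frac{P(wv)P(wv')}{P(w)},$$
where the sum is over those $w\in W_{a+1}$ for which $wv$ and $wv'$ are reduced. These form a $1-O(1/q)$ fraction of $W_{a+1}$. Since $2a+1\leq\ell-1$, Lemma~\ref{lem:prefix} gives
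$$\E\bar\kappa(v,v')=\big(1+O(1/q)\big)\frac{|W_{a+1}|^2}{|W_{2a+1}|^2}=\big(1+O(1/q)\big)\upsilon(v,v').$$
The second condition now follows with high probability from~(\ref{eq:omega}) and Lemma~\ref{lem:sample} with $\tau=\lambda/2$.
\end{proof}

The following informal remark explains why the weights~(\ref{eq:weights}) matter. Balance up to $L=2a$ will show that, in an approximately harmonic configuration, opposite edges of a relator are nearly antiparallel \emph{on average over the weighting}. Near the critical density, only about a $q^{-1/2}$ fraction of the relators overlap another one in $a+1$ letters. Under uniform weights, the error in the average could be concentrated on exactly these relators. As in~\cite{Gol21}, the remedy is to scale the rare class up to full weight. By~(\ref{eq:omega}), the class is still large enough for its window graphs to expand when $d\ell>a+\frac12$.

\section{Local expansion and fixed points}
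\label{sec:local}
This section proves the following deterministic criterion, from which the main results follow.

\begin{theorem}
\label{thm:criterion}
Let $\Gamma$ be a quotient of the free group on $n\geq2$ generators, and let $\ell\geq3$.
\begin{enumerate}
\item If $2\leq p<\infty$ and $\Gamma$ has a symmetric $(\lfloor\ell/2\rfloor+1,\frac1{2\ell},p)$-balanced weighting, then $\Gamma$ has property $\FL^p$.
\item If $\ell=4a$ and $\Gamma$ has a $\frac1{100\ell^2}$-balanced pair weighting, then $\Gamma$ has property (T).
\end{enumerate}
\end{theorem}

In the next two proofs, $\nu$ gives weight $\omega=1/M$ to each of the $M$ relators, and $L=\lfloor\ell/2\rfloor+1\leq\ell-1$. Then $\lceil L/2\rceil=\lfloor\ell/4\rfloor+1$, so Proposition~\ref{prop:balanced} applies with $N\leq\frac43q^{\lfloor\ell/4\rfloor+1}$.

\begin{proof}[Proof of Theorem~\ref{thm:gromov}]
For the first statement, take $\tau=\frac1{12\ell}$, which exceeds $5q^{L-\ell}$ for large $\ell$. If $C=1152\,q\log q$, then $\tau^2/(6\omega N)\geq\ell\log q$. So with probability at least $1-12\ell^2Nq^{-\ell}=1-o(1)$, the weighting $\nu^\sym$ is $(L,\frac1{2\ell},2)$-balanced, and Theorem~\ref{thm:criterion} applies.

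For the second statement we may assume $d\leq\frac12$. Take $\tau=q^{-(d-1/4)\ell/4}$, which again lies between $5q^{L-\ell}$ and $\frac12$ for large $\ell$. Now $\tau^2/(\omega N)$ grows exponentially in $\ell$, so the conclusion of Proposition~\ref{prop:balanced} holds with high probability. We have $3(2\tau)^{2/p}\leq\frac1{2\ell}$ whenever
$$p\leq\frac{2\log(1/(2\tau))}{\log(6\ell)},$$
and the right hand side is of order $\ell/\log\ell$. Theorem~\ref{thm:criterion} gives $\FL^p$ for all such $p\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gonal}]
Suppose first that $4\nmid\ell$. The hypothesis then says that $d\ell>\lfloor\ell/4\rfloor+1$, so $\omega N=q^{-\Omega(1)}$. Apply Proposition~\ref{prop:balanced} with $\tau=\frac1{12\ell}$, followed by the first part of Theorem~\ref{thm:criterion} with $p=2$.

If $\ell=4a$, the hypothesis says that $d\ell>a+\frac12$. Apply Proposition~\ref{prop:pairs}, followed by the second part of Theorem~\ref{thm:criterion}.
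\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}
Let $\Gamma$ act on $X=L^p$ by affine isometries, with linear part $\pi$. For a point $x\in X$ and uniform $s\in S$, define
$$b(s)=sx-x,\qquad\cE(x)=\E_s\|b(s)\|^p,\qquad D=\E_sJ(b(s)).$$
Note that $\pi(s)^{-1}b(s)=-b(s^{-1})$. If $x$ is not a fixed point, let
$$\delta(x)=\frac{\|D\|}{\cE(x)^{1/p'}},$$
which measures how far the orbit of $x$ is from being harmonic. The first lemma reduces our task to a lower bound on $\delta$.

\begin{lemma}
\label{lem:fixed}
If there is $\delta_0>0$ such that $\delta(x)\geq\delta_0$ for every $x$ that is not fixed, then the action has a fixed point.
\end{lemma}
\begin{proof}
The derivative of $\cE$ at $x$ in the direction $y$ is
$$p\,\E_s\ip{J(b(s))}{\pi(s)y-y}=p\,\E_s\ip{-J(b(s^{-1}))-J(b(s))}{y}=-2p\ip{D}{y}.$$
So wherever $F=\cE^{1/p}$ is nonzero, its derivative has norm $2\delta(x)\geq2\delta_0$. The point given by Theorem~\ref{thm:ekeland} with $\epsilon=\delta_0$ cannot have such a derivative, so $F$ vanishes there.
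\end{proof}

From now on fix a point $x$ that is not fixed, and write $\delta=\delta(x)$. After rescaling the action we may assume that $\cE(x)=1$, so that $\|D\|=\delta$. A word $s_1s_2\cdots$ traces the path $x_j=s_1\cdots s_jx$, whose edge vectors are
$$e_j=x_j-x_{j-1}=\pi(s_1\cdots s_{j-1})b(s_j).$$
For $v=v_1\cdots v_j\in W_j$, let $\phi(v)=\pi(v_1\cdots v_{j-1})b(v_j)$ be its last edge vector. The last letter of a uniform $v\in W_j$ is uniform, so $\E_v\|\phi(v)\|^p=1$.

The next lemma shows that along a uniformly random reduced word, edge vectors have almost no negative correlation.

\begin{lemma}
\label{lem:free}
For $t\geq1$, let $c_t^0$ be the expectation of $\ip{J(e_1)}{e_t}$ over a uniform word in $W_t$. Then $c_t^0\geq-2\delta$.
\end{lemma}
\begin{proof}
We have $c_1^0=1$. For $t\geq2$, applying $\pi(s_1)^{-1}$ to both vectors gives
$$\ip{J(e_1)}{e_t}=\ip{-J(b(s_1^{-1}))}{\phi(s_2\cdots s_t)}.$$
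The word $s_2\cdots s_t$ is uniform in $W_{t-1}$, and given this word, $s_1^{-1}$ is uniform in $S\setminus\{s_2\}$. The conditional mean of $-J(b(s_1^{-1}))$ is therefore $\frac1qJ(b(s_2))-\frac{q+1}{q}D$. It follows that
$$c_t^0\geq\frac1qc_{t-1}^0-\frac43\delta.$$
Since $q\geq3$, the claim follows by induction.
\end{proof}

We now transfer this estimate to relators. For a symmetric weighting $\nu$ and $1\leq t\leq\ell$, let
$$c_t=\int\ip{J(e_1)}{e_t}\,d\nu.$$

\begin{lemma}
\label{lem:relators}
We have $\sum_{t=1}^\ell c_t=0$, and $c_t=c_{\ell+2-t}$ for $2\leq t\leq\ell$. If $\nu$ is $(L,\lambda,p)$-balanced, then
$$c_1\geq1-\lambda\qquad\text{and}\qquad c_t\geq-2\delta-\lambda\quad\text{for }2\leq t\leq L.$$
\end{lemma}
\begin{proof}
Each word $r=s_1\cdots s_\ell$ in the support of $\nu$ is trivial in $\Gamma$, so its path is closed and $\sum_te_t=0$. This proves the first identity.

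For the second, read indices modulo $\ell$. The word $s_1^{-1}s_\ell^{-1}\cdots s_2^{-1}$ is a rotation of $r^{-1}$. Its path is $j\mapsto s_1^{-1}x_{1-j}$, so its $t$th edge vector is $-\pi(s_1)^{-1}e_{2-t}$. The integrand of $c_t$ at this word thus equals $\ip{J(e_1)}{e_{2-t}}$. The identity follows because $\nu$ is symmetric.

The bound on $c_1=\int\|b(s_1)\|^p\,d\nu$ follows from the condition on first letters. For $2\leq t\leq L$, write $s_1\cdots s_t=uv$ with $|u|=\lfloor t/2\rfloor$. Then $e_t=\pi(u)\phi(v)$, so
$$\ip{J(e_1)}{e_t}=\ip{\psi(u)}{\phi(v)},\qquad\text{where }\psi(u)=J\big(\pi(u)^{-1}b(u_1)\big).$$
Here $\E_u\|\psi(u)\|^{p'}=\cE(x)=1$. Summing against $\nu_t$ gives $c_t$, and summing against $\rho_t$ gives $c_t^0$. Thus~(\ref{eq:mixing}) gives $|c_t-c_t^0|\leq\lambda$, and Lemma~\ref{lem:free} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}, part 1]
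Let $\lambda=\frac1{2\ell}$. For every $2\leq t\leq\ell$, one of $t$ and $\ell+2-t$ is at most $\lfloor\ell/2\rfloor+1$. Lemma~\ref{lem:relators} therefore gives
$$0=\sum_{t=1}^\ell c_t\geq1-\lambda-(\ell-1)(2\delta+\lambda)\geq\frac12-2\ell\delta.$$
Hence $\delta\geq\frac1{4\ell}$, and Lemma~\ref{lem:fixed} provides a fixed point.
\end{proof}

For the second part, $X$ is a Hilbert space and $J$ is the identity. With one window fewer, the same computation shows that opposite edges nearly cancel.

\begin{lemma}
\label{lem:opposite}
Let $p=2$ and $\ell=2h$, and let $\nu$ be a symmetric $(h,\lambda,2)$-balanced weighting. Then
$$\int\|e_1+e_{h+1}\|^2\,d\nu\leq2\ell(2\delta+\lambda).$$
\end{lemma}
\begin{proof}
By rotation invariance, $\int\|e_{h+1}\|^2\,d\nu=c_1$, so the left hand side equals $2(c_1+c_{h+1})$. Lemma~\ref{lem:relators} gives
$$c_1+c_{h+1}=-2\sum_{t=2}^hc_t\leq2(h-1)(2\delta+\lambda).\qedhere$$
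\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}, part 2]
Let $\lambda=\frac1{100\ell^2}$, and let $\kappa$ be a $\lambda$-balanced pair weighting. By Lemma~\ref{lem:fixed}, it suffices to derive a contradiction from $\delta\leq\lambda$. We do so by bounding
$$Q=\sum_{v,v'\in W_a}\bar\kappa(v,v')\,\|\phi(v)-\phi(v')\|^2$$
from above and from below.

Consider a pair $(r,r')=(wv\cdots,wv'\cdots)$ in the support of $\kappa$, where $|w|=a+1$ and $|v|=|v'|=a$. Let $e_j$ and $e'_j$ be the edge vectors of the two words. Then $e_1=e'_1$, while $e_{2a+1}=\pi(w)\phi(v)$ and $e'_{2a+1}=\pi(w)\phi(v')$. Therefore
$$\|\phi(v)-\phi(v')\|^2=\|e_{2a+1}-e'_{2a+1}\|^2\leq2\|e_1+e_{2a+1}\|^2+2\|e'_1+e'_{2a+1}\|^2.$$
The weighting $\nu=\frac12(\kappa^1+\kappa^2)^\sym$ satisfies $\kappa^1+\kappa^2\leq4\ell\nu$. Integrating against $\kappa$ and applying Lemma~\ref{lem:opposite} gives
$$Q\leq8\ell\int\|e_1+e_{2a+1}\|^2\,d\nu\leq16\ell^2(2\delta+\lambda)<\frac12.$$

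For the lower bound, we first check that $\|\E_v\phi(v)\|\leq2\delta+\frac13$ for uniform $v\in W_a$. If $a=1$, then $\E_v\phi(v)=D$. If $a\geq2$, then given $v_1,\dots,v_{a-1}$, the vector $b(v_a)$ has mean $\frac{q+1}{q}D-\frac1qb(v_{a-1}^{-1})$. The expected norm of this mean is at most $\frac43\delta+\frac1q$, which proves the claim.

Now expand the square in $Q$. We use the row and column sums of $\bar\kappa$ for the two squared norms, and~(\ref{eq:mixing}) with $\theta=\bar\kappa-\upsilon$ for the cross term. This gives
$$Q\geq2(1-\lambda)-2\big(\|\E_v\phi(v)\|^2+\lambda\big)\geq2-4\lambda-2\Big(2\delta+\frac13\Big)^2>1,$$
which contradicts the upper bound.
\end{proof}

\section{Discussion and future directions}
\label{sec:conc}
\.Zuk's method cuts each relator into three pieces, and needs every word of length $\ell/3$ to occur as a piece. Theorem~\ref{thm:criterion} instead compares the edges of a relator two at a time. Any two edges lie on an arc of about $\ell/2$ letters, and the graph between the two halves of such an arc expands once words of length about $\ell/4$ occur often. This accounts for the density $\frac14$. When $\ell=4a$, the two opposite edges are separated by a middle letter that belongs to neither half, and the weights of Section~\ref{sec:overlap} reduce its cost from a factor of $q$ to a factor of $\sqrt q$.

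Theorem~\ref{thm:gonal} is sharp for $\ell=4$ and $\ell=6$ by~\cite{Odr19}. We expect $\frac{\ell+2}{4\ell}$ to be the threshold for every even $\ell$, but we have not proved a matching lower bound. For $\ell\equiv1\pmod4$ the last window also has odd length. However, each edge then has two opposite edges, Lemma~\ref{lem:opposite} does not apply, and we do not know whether reweighting improves our bound.

In Gromov's model, we do not determine what happens at density exactly $\frac14$, or whether the factor $\ell^3$ in Theorem~\ref{thm:gromov} is needed. The factor $\log\ell$ in the range of $p$ comes from adding $\ell$ separate error terms, and may be removable. Finally, our proof transports edge vectors along a relator by linear isometries. It would be interesting to know which fixed point properties on nonlinear spaces also begin at density $\frac14$.

\end{document}
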